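\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\CR}{\mathbf{CR}}
\newcommand{\CS}{\mathbf{CS}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mT}{\mathcal{T}}
\DeclareMathOperator{\alf}{alph}

\begin{document}

\title[The join of aperiodic semigroups and groups]{The membership problem for the join\\ of aperiodic semigroups and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pseudovariety $\bA\vee\bG$ consists of the semigroups that divide a direct product of a finite aperiodic semigroup and a finite group. We prove that its membership problem is decidable, answering a question that goes back to Rhodes and Sch\"utzenberger. More generally, for every pseudovariety $\bV$ of completely regular semigroups, the join $\bA\vee\bV$ has computable pointlike sets whenever $\bV$ has. We also show that such a join is finitely based only when $\bV$ consists of bands.
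\end{abstract}

\maketitle

\section{Background, motivation, and overview}
\label{sec:introduction}

A finite semigroup is called \emph{aperiodic} if all its subgroups are trivial. Each element $s$ of a finite semigroup has a unique idempotent power $s^\omega$. Writing $s^{\omega+1}$ for $s^\omega s$, one can express aperiodicity by the law $x^{\omega+1}=x^\omega$. A semigroup \emph{divides} another one if it is a homomorphic image of a subsemigroup of the latter. By the Krohn--Rhodes theorem, every finite semigroup divides an iterated wreath product of aperiodic semigroups and groups. Direct products yield much less. For instance, the law
\[
(y^\omega x^{\omega+1})^\omega=(y^\omega x^\omega)^\omega
\]
holds in all finite aperiodic semigroups and in all finite groups, and hence in all divisors of their direct products. It fails in the monoid of all maps of a 2-element set, acting on the right: if $y$ is a constant and $x$ is the transposition, then the two sides are different constants.

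A \emph{pseudovariety} is a class of finite semigroups closed under finite direct products and divisors. It is \emph{decidable} if some algorithm recognizes its members from their multiplication tables. Let $\bA$ and $\bG$ stand for the pseudovarieties of all finite aperiodic semigroups and all finite groups. Their join $\bA\vee\bG$ consists of the divisors of the products $N\times G$ with $N\in\bA$ and $G\in\bG$. The question of whether $\bA\vee\bG$ is decidable is usually attributed to Rhodes and Sch\"utzenberger; see \cite{Alm94,RS09} for background on join problems. To the best of our knowledge, it has remained open.

No general principle supplies an answer. Albert, Baldinger, and Rhodes \cite{ABR92} showed that joins do not preserve decidability, and Auinger and Steinberg \cite{AS03} found a decidable pseudovariety of groups whose join with $\bA$ is undecidable. Volkov \cite{Vol95} proved that $\bA\vee\bG$ has no finite basis of pseudoidentities. On the positive side, McAlister \cite{McA80} characterized the orthodox members of $\bA\vee\bG$. Decidability is also known when $\bA$ is replaced by the smaller pseudovariety of $\mathscr J$-trivial semigroups \cite{AAZ99,Ste98} or of $\mathscr R$-trivial semigroups \cite{ACZ05}. Once one of the factors $N$, $G$ is fixed, the theorems of Henckell \cite{Hen88} and Ash \cite{Ash91} on pointlike sets decide whether a suitable second factor exists. The difficulty is to bound one factor without knowing the other. We show that the aperiodic factor can be computed in advance, and that the same factor serves for all groups and even for all completely regular semigroups.

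Our arguments resemble the method by which Gusev and Volkov \cite{GV} proved that the endomorphism semiring of the 3-element chain is nonfinitely based. They compare a word $UV\overline{U}VU$, in which $\overline U$ has the same letters as $U$, with the word $UV\overline{U}VU\cdot V\overline{U}VU$ that makes one more turn. The semigroup under study does not notice the extra turn. A specially built critical semigroup does, but it loses this ability when any one of its generators is removed. In our setting, extra turns through a word with the same letters are invisible to completely regular semigroups if their number is chosen properly, and this lets us reroute long words at will. That is the step which makes the aperiodic factor independent of the group. A series of critical semigroups, used as in \cite{GV}, extends Volkov's theorem to joins with completely regular semigroups. The rerouting is carried out within an induction scheme that Place and Zeitoun \cite{PZ16}, following Wilke \cite{Wil99}, used to reprove Henckell's theorem; see also \cite{vGS19}.

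Section~\ref{sec:pointlike} collects the facts about pointlike sets that we need. Section~\ref{sec:detours} introduces the rerouting and outlines the proof, whose central part occupies Section~\ref{sec:partitions}. The critical semigroups are built in Section~\ref{sec:critical}, and the theorems are stated and proved in Section~\ref{sec:main}. For Green's relations and Rees matrix semigroups, we refer to \cite{How95}.

\section{Pointlike sets}
\label{sec:pointlike}

\subsection{Preliminaries}
Alphabets are finite, and so are all semigroups except the free ones. For an alphabet $X$, we denote by $X^+$ and $X^*$ the free semigroup and the free monoid over $X$. The set of letters occurring in a word $w$ is $\alf(w)$.

A semigroup is \emph{completely regular} if it is a union of groups. Let $\CR$ and $\CS$ be the pseudovarieties of completely regular and completely simple semigroups. By Clifford's theorem, every $C\in\CR$ is a semilattice of completely simple semigroups. Consequently:
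\begin{itemize}
\item[($\ast$)] if $\gamma\colon X^+\to C\in\CR$ is a homomorphism and $\alf(u)=\alf(v)$, then $\gamma(u)\mathrel{\mathscr R}\gamma(uv)\mathrel{\mathscr L}\gamma(v)$.
\end{itemize}

For any pseudovariety $\bV$, the join $\bA\vee\bV$ consists of the divisors of the products $N\times C$ with $N\in\bA$ and $C\in\bV$. Lifting the images of letters, one sees that every homomorphism from $X^+$ to a member of $\bA\vee\bV$ factors through a homomorphism $(\alpha,\gamma)\colon X^+\to N\times C$ with $N\in\bA$ and $C\in\bV$.

The \emph{star-free} subsets of $X^+$ are those obtained from $\varnothing$ and the single letters by union, product, and complement in $X^+$. Their syntactic semigroups are aperiodic \cite{Sch65}. If $Y\subseteq X$, then $Y^+$ is star-free in $X^+$, and hence so is every star-free subset of $Y^+$.

\subsection{Pointlike sets and separation}
Let $\rho\colon X^+\to S$ be a homomorphism. A nonempty set $P\subseteq S$ is \emph{$\bV$-pointlike for $\rho$} if for every homomorphism $\alpha\colon X^+\to N\in\bV$, there is $n\in N$ with $P\subseteq\rho(\alpha^{-1}(n))$. These are exactly the $\bV$-pointlike subsets of the semigroup $\rho(X^+)$ in the usual sense \cite{RS09}, so we omit $\rho$ when it is onto.

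We say that $\bV$ \emph{separates} languages $K,K'\subseteq X^+$ if $\alpha(K)\cap\alpha(K')=\varnothing$ for some homomorphism $\alpha\colon X^+\to N\in\bV$. Thus, a pair $\{s,t\}$ fails to be $\bV$-pointlike for $\rho$ exactly when $\bV$ separates $\rho^{-1}(s)$ and $\rho^{-1}(t)$.

\begin{lemma}
\label{lem:membership}
A semigroup $S$ lies in $\bV$ if and only if no $2$-element subset of $S$ is $\bV$-pointlike.
\end{lemma}

\begin{proof}
Let $\rho\colon X^+\to S$ be onto. If $S\in\bV$, take $\alpha:=\rho$. Conversely, choose a separating homomorphism for each pair and let $\alpha$ be their direct product. Then $\rho$ factors through $\alpha$, whence $S\in\bV$.
\end{proof}

We say that $\bV$ has \emph{decidable separation} if one can decide whether $\bV$ separates two given regular languages. Let $\bG_p$, $\bG_{\mathrm{nil}}$, and $\mathbf{Ab}$ denote the pseudovarieties of $p$-groups, nilpotent groups, and abelian groups.

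\begin{proposition}
\label{prop:known}
\textup{(a)} The $\bG$-pointlike subsets of a finite semigroup are computable.

\textup{(b)} Each of $\bG$, $\bG_p$, $\bG_{\mathrm{nil}}$, $\mathbf{Ab}$, and $\CS$ has decidable separation.
\end{proposition}

\begin{proof}
Claim (a) is due to Ash \cite{Ash91}; see also \cite{HMPR91}.

A pseudovariety of groups $\bH$ separates $K$ and $K'$ if and only if $1$ is outside the closure of the rational set $K^{-1}K'$ in the pro-$\bH$ topology of the free group. Membership in the closure of a rational set is decidable for $\bG$ by \cite{PR91,RZ93}, for $\bG_p$ by \cite{RZ94}, for $\bG_{\mathrm{nil}}$ by \cite{ASS17}, and for $\mathbf{Ab}$ by \cite{Del98}.

The case of $\CS$ reduces to that of $\bG$. For $u=a_1\cdots a_n$, put
\[
\partial u:=(a_1,a_2)(a_2,a_3)\cdots(a_{n-1},a_n)\in(X\times X)^*.
\]
Let $\gamma$ map $X^+$ to a Rees matrix semigroup over a group $G$ with sandwich matrix $(p_{\lambda i})$, say $\gamma(a)=(i_a,g_a,\lambda_a)$. Then $\gamma(u)=(i_{a_1},g_{a_1}\eta(\partial u),\lambda_{a_n})$, where $\eta\colon(X\times X)^*\to G$ is given by $\eta(a,b):=p_{\lambda_ai_b}g_b$. Conversely, every homomorphism $\eta$ arises in this way with $\gamma(a)=(a,1,a)$. Write $K_{ab}$ for the set of words of $K$ that begin with $a$ and end with $b$. We see that $\CS$ separates $K$ and $K'$ if and only if, for all $a,b\in X$, some finite group separates $\partial K_{ab}$ and $\partial K'_{ab}$. The latter languages are effectively regular.
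\end{proof}

\subsection{Aperiodic pointlike sets}
For $\rho\colon X^+\to S$, let $\mP(\rho)$ be the family of all sets that are $\bA$-pointlike for $\rho$. The next lemma is the easy half of Henckell's theorem \cite{Hen88}, and we include its proof.

\begin{lemma}
\label{lem:henckell}
\textup{(a)} The family $\mP(\rho)$ contains the singletons $\{\rho(w)\}$ and is closed under nonempty subsets and setwise products. In particular, it is a finite semigroup.

\textup{(b)} If $\mH$ is a subgroup of $\mP(\rho)$, then $\bigcup\mH\in\mP(\rho)$.

\textup{(c)} If $\mT$ is a subsemigroup of $\mP(\rho)$ and $Z$ lies in the least ideal of $\mT$, then $Z\cdot\bigl(\bigcup\mT\bigr)\cdot Z\in\mP(\rho)$.
\end{lemma}

\begin{proof}
Claim (a) follows from the definition and the inclusion $\alpha^{-1}(n)\alpha^{-1}(n')\subseteq\alpha^{-1}(nn')$.

For (b), take $\alpha\colon X^+\to N\in\bA$. The pairs $(P,n)\in\mH\times N$ with $P\subseteq\rho(\alpha^{-1}(n))$ form a semigroup $Q$ that projects onto $\mH$. If $e$ is an idempotent in the least ideal of $Q$, then $eQe$ is a group that still projects onto $\mH$. As $N$ is aperiodic, the projection of $eQe$ to $N$ is a single element $n$. Hence $\bigcup\mH\subseteq\rho(\alpha^{-1}(n))$.

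For (c), note that $Z\mT Z$ is contained in the $\mathscr H$-class of $Z$ in $\mT$. This class is a group, so (b) and (a) apply.
\end{proof}

\section{Detours and tight languages}
\label{sec:detours}

Throughout this section and the next one, we fix a homomorphism $\varphi\colon X^+\to M$ to a finite semigroup such that
\begin{equation}
\label{eq:content}
\varphi(u)=\varphi(v)\quad\text{implies}\quad\alf(u)=\alf(v),
\end{equation}
and we put $\ell:=|M|+1$. A \emph{test} is a homomorphism $\rho=(\varphi,\gamma)\colon X^+\to M\times C$, where $C\in\CR$ and $\gamma\colon X^+\to C$ are arbitrary. An \emph{exponent} of the test is an integer $r\ge1$ such that $c^r$ is idempotent for all $c\in C$. Every test has arbitrarily large exponents.

\subsection{Detours}
Suppose that a word runs through a loop $y$, as seen by $\varphi$. We may then add turns through any word $y'$ that $\varphi$ does not distinguish from $y$, although $\gamma(y')$ may differ from $\gamma(y)$.

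\begin{lemma}
\label{lem:detour}
Let $\rho=(\varphi,\gamma)$ be a test with exponent $r$, and let $x,y,y'\in X^+$ satisfy $\varphi(y')=\varphi(y)$.
\begin{itemize}
\item[\textup{(a)}] If $\varphi(xy)=\varphi(x)$, then $\rho\bigl(xy(y'y)^r\bigr)=\rho(xy)$.
\item[\textup{(b)}] If $\varphi(yx)=\varphi(x)$, then $\rho\bigl((yy')^ryx\bigr)=\rho(yx)$.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove (a). Right multiplication by $\varphi(y)=\varphi(y')$ fixes $\varphi(x)$, so both words have the value $\varphi(x)$ in $M$. By \eqref{eq:content}, $\alf(y')=\alf(y)$, and ($\ast$) shows that the idempotent $\gamma((y'y)^r)$ is $\mathscr L$-related to $\gamma(y)$. An idempotent is a right identity for its $\mathscr L$-class. Therefore, $\gamma(y(y'y)^r)=\gamma(y)$.
\end{proof}

\subsection{Tight languages}
Call a nonempty language $L\subseteq X^+$ \emph{tight} if $\rho(L)\in\mP(\rho)$ for every test $\rho$. By Lemma~\ref{lem:henckell}(a), one-word languages are tight, and so are nonempty subsets and products of tight languages.

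A \emph{tight substitution} on an alphabet $\Sigma$ assigns a tight regular language $\sigma(b)\subseteq X^+$ to each $b\in\Sigma$. We extend $\sigma$ to words by taking products and to languages by taking unions. Then $\sigma(t)$ is tight for every word $t\in\Sigma^+$. A \emph{tight partition} for $\sigma$ is a finite partition of $\Sigma^+$ into nonempty star-free languages $K$ such that each $\sigma(K)$ is tight.

\subsection{Outline of the proof that $\bA\vee\bG$ is decidable}
We are going to construct a partition of $X^+$ into finitely many tight star-free languages. Its classes can be told apart by one aperiodic semigroup $N$. Tightness says that no further aperiodic semigroup can help within a class: any words from one class can be replaced by words that this further semigroup identifies, without changing their values in $M$ or in a given group. What remains is to separate finitely many pairs of regular languages by groups, which Proposition~\ref{prop:known} allows us to decide.

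For a single test, a suitable partition is provided by Henckell's theorem, but it depends on the test. In our construction, the induction parameter lives in $M$ alone. The tests appear only in two terminal cases, and there Lemma~\ref{lem:detour} shows that a partition defined in terms of the number $\ell$ works for all of them.

\section{Tight partitions}
\label{sec:partitions}

For a tight substitution $\sigma$ on $\Sigma$, put $U_\sigma:=\varphi\sigma(\Sigma^+)$. This is the subsemigroup of $M$ generated by the sets $\varphi\sigma(b)$, $b\in\Sigma$. We begin with the two terminal cases.

\begin{lemma}
\label{lem:oneletter}
If $\Sigma=\{b\}$, then the languages $\{b\},\dots,\{b^{\ell-1}\}$ and $b^\ell b^*$ form a tight partition for $\sigma$.
\end{lemma}

\begin{proof}
Only the tightness of $\sigma(b^\ell b^*)$ needs proof. Fix a test $\rho$ and let $P:=\rho\sigma(b)\in\mP(\rho)$. All sufficiently high powers of $P$ lie in a subgroup $\mH$ of $\mP(\rho)$.

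Take $w=w_1\cdots w_n$, where $n\ge\ell$ and all $w_i\in\sigma(b)$. Since $\ell>|M|$, there are $1\le i<j\le\ell$ with $\varphi(w_1\cdots w_i)=\varphi(w_1\cdots w_j)$. Apply Lemma~\ref{lem:detour}(a) to $x:=w_1\cdots w_i$ and $y=y':=w_{i+1}\cdots w_j$. It gives $\rho(w)\in P^{n+2r(j-i)}$ for every exponent $r$ of the test. Choosing $r$ large, we get $\rho(w)\in\bigcup\mH$. Thus $\rho\sigma(b^\ell b^*)\subseteq\bigcup\mH$, and Lemma~\ref{lem:henckell} completes the proof.
\end{proof}

\begin{lemma}
\label{lem:saturated}
Suppose that
\begin{equation}
\label{eq:saturated}
\varphi\sigma(b)\,U_\sigma=U_\sigma=U_\sigma\,\varphi\sigma(b)\quad\text{for all }b\in\Sigma.
\end{equation}
Then the languages $\{t\}$, where $t\in\Sigma^+$ has length less than $2\ell$, and the languages $p\Sigma^*q$, where $p,q\in\Sigma^\ell$, form a tight partition for $\sigma$.
\end{lemma}

\begin{proof}
These languages are star-free and partition $\Sigma^+$. We have to show that each $\sigma(p\Sigma^*q)$ is tight. Fix a test $\rho$ with exponent $r$. The sets $\rho\sigma(t)$, $t\in\Sigma^+$, form a subsemigroup $\mT$ of $\mP(\rho)$. Choose $z\in\Sigma^+$ such that $Z:=\rho\sigma(z)$ lies in the least ideal of $\mT$. We claim that
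\begin{equation}
\label{eq:reroute}
\rho\sigma(p)\subseteq\rho\sigma(pz\Sigma^+)\quad\text{and}\quad\rho\sigma(q)\subseteq\rho\sigma(\Sigma^+zq).
\end{equation}

Let $p=b_1\cdots b_\ell$ and take $w=w_1\cdots w_\ell$ with $w_i\in\sigma(b_i)$. Choose $1\le i<j\le\ell$ such that $\varphi(w_1\cdots w_i)=\varphi(w_1\cdots w_j)$, and put
\[
x:=w_1\cdots w_i,\qquad y:=w_{i+1}\cdots w_j,\qquad t:=b_{j+1}\cdots b_\ell\,z.
\]
Repeated use of \eqref{eq:saturated} gives $U_\sigma=\varphi\sigma(t)\,U_\sigma=\varphi\sigma(t\Sigma^+)$. Since $\varphi(y)\in U_\sigma$, there is $y'\in\sigma(t\Sigma^+)$ with $\varphi(y')=\varphi(y)$. By Lemma~\ref{lem:detour}(a), the word
\[
w':=xy\,(y'y)^r\,w_{j+1}\cdots w_\ell
\]
satisfies $\rho(w')=\rho(w)$. Moreover, $xy\in\sigma(b_1\cdots b_j)$, whence
\[
w'\in\sigma(b_1\cdots b_j\,t\,\Sigma^+)=\sigma(pz\Sigma^+).
\]
This proves the first inclusion in \eqref{eq:reroute}. The second follows symmetrically, using the suffixes of a word in $\sigma(q)$, Lemma~\ref{lem:detour}(b), and the other equality in \eqref{eq:saturated}.

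From \eqref{eq:reroute} we obtain
\[
\rho\sigma(p\Sigma^*q)\subseteq\rho\sigma(pz\Sigma^+zq)=\rho\sigma(p)\cdot Z\cdot\Bigl(\bigcup\mT\Bigr)\cdot Z\cdot\rho\sigma(q).
\]
The right-hand side belongs to $\mP(\rho)$ by Lemma~\ref{lem:henckell}(c) and (a), and hence so does the left-hand side.
\end{proof}

Observe that the word $z$ depends on the test, while the partition does not. The induction step requires the following well-known property of star-free languages.

\begin{lemma}
\label{lem:blocks}
Let $b\in\Sigma$ and $\Delta:=\Sigma\setminus\{b\}\ne\varnothing$. Suppose that star-free languages $\lambda(\theta)$, indexed by the letters $\theta$ of an alphabet $\Theta$, partition $b^+\Delta^+$, and extend $\lambda$ to words and languages over $\Theta$. Then the languages $\lambda(t)$, $t\in\Theta^+$, partition $(b^+\Delta^+)^+$, and $\lambda(K)$ is effectively star-free for every star-free $K\subseteq\Theta^+$.
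\end{lemma}

\begin{proof}
Each word in $(b^+\Delta^+)^+$ has a unique factorization into words from $b^+\Delta^+$, which gives the first claim. For the second, induct on a star-free expression for $K$. The map $\lambda$ preserves unions and products. By the first claim, $\lambda(\Theta^+\setminus K)=\lambda(\Theta^+)\setminus\lambda(K)$, and the language $\lambda(\Theta^+)=b\Sigma^*\Delta$ is star-free.
\end{proof}

\begin{proposition}
\label{prop:partition}
There is an algorithm that, given $\varphi$ and a tight substitution $\sigma$, constructs a tight partition for $\sigma$.
\end{proposition}

\begin{proof}
We induct on the pair $(|U_\sigma|,|\Sigma|)$, ordered lexicographically. If $|\Sigma|=1$ or \eqref{eq:saturated} holds, then Lemma~\ref{lem:oneletter} or Lemma~\ref{lem:saturated} gives the partition. Otherwise, $|\Sigma|\ge2$ and, up to left-right symmetry, there is $b\in\Sigma$ with
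\[
\varphi\sigma(b)\,U_\sigma\subsetneq U_\sigma.
\]
Put $\Delta:=\Sigma\setminus\{b\}$. Lemma~\ref{lem:oneletter} gives a tight partition $\mK_b$ of $b^+$ for the restriction of $\sigma$ to $\{b\}$. Restricting $\sigma$ to $\Delta$ does not enlarge $U_\sigma$ and shrinks the alphabet, so the induction assumption gives a tight partition $\mK_\Delta$ of $\Delta^+$.

Consider the alphabet $\Theta:=\mK_b\times\mK_\Delta$ and define $\lambda(K,K'):=KK'$. These languages are star-free and partition $b^+\Delta^+$. The substitution $\tau$ on $\Theta$ given by
\[
\tau(K,K'):=\sigma\lambda(K,K')=\sigma(K)\sigma(K')
\]
is tight, because a product of tight regular languages is tight and regular. Furthermore,
\[
U_\tau=\varphi\sigma\bigl((b^+\Delta^+)^+\bigr)\subseteq\varphi\sigma(b\Sigma^+)=\varphi\sigma(b)\,U_\sigma\subsetneq U_\sigma.
\]
Hence the induction assumption yields a tight partition $\mK_\Theta$ of $\Theta^+$ for $\tau$. By Lemma~\ref{lem:blocks}, the languages $\lambda(K)$, $K\in\mK_\Theta$, are star-free and partition $(b^+\Delta^+)^+$. Each $\sigma\lambda(K)=\tau(K)$ is tight.

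Every word in $\Sigma^+$ factors uniquely as $t_1t_2t_3$ with $t_1\in\Delta^*$, $t_2\in(b^+\Delta^+)^*$, and $t_3\in b^*$. Therefore, $\Sigma^+$ is partitioned by the products
\[
K_1\,\lambda(K_2)\,K_3,\qquad K_1\in\mK_\Delta,\quad K_2\in\mK_\Theta,\quad K_3\in\mK_b,
\]
in which one or two of the three factors may be omitted. Each such product is star-free, and its image under $\sigma$ is a product of tight languages. This is the required partition.

The choice between the cases depends only on the computable sets $\varphi\sigma(b)\subseteq M$, and all the constructions are effective. In particular, the algorithm never has to examine a test.
\end{proof}

\begin{corollary}
\label{cor:nu}
Given $\varphi$, one can construct a homomorphism $\nu$ from $X^+$ onto a finite aperiodic semigroup $N$ such that $\nu^{-1}(n)$ is tight for every $n\in N$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:partition} to $\Sigma:=X$ and $\sigma(a):=\{a\}$. Let $\nu$ be the direct product of the syntactic homomorphisms of the resulting star-free languages, and let $N$ be its image. Then $N$ is aperiodic, and each $\nu^{-1}(n)$ is contained in one class of the partition.
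\end{proof}

\section{The semigroups $T_m$}
\label{sec:critical}

We now build the critical semigroups. The inner layer of the construction is a Rees matrix semigroup over a twisted cycle, of the kind used in \cite{Vol95}; iterated Rees matrix constructions were used for a similar purpose in \cite{RS05}. The outer layer serves to give all the relevant words the same letters.

Let $G=\langle g\rangle$ be a group of prime order and let $m\ge3$. Denote by $R_m$ the Rees matrix semigroup with zero over $G$ with both index sets $\{1,\dots,m\}$, whose only nonzero sandwich entries are
\[
q_{ii}=1\ \ (1\le i\le m),\qquad q_{i,i+1}=1\ \ (1\le i<m),\qquad q_{m1}=g.
\]
The elements $e_i:=(i,1,i)$ are idempotents, and $e_1e_2\cdots e_me_1=(1,g,1)$. Let $R_m^1$ be $R_m$ with an identity adjoined. Define $T_m$ to be the set of all triples $[i,a,j]$ with $0\le i,j\le m$ and $a\in R_m^1$, multiplied by the rule
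\[
[i,a,j]\,[k,b,l]:=[i,\,a\,p_{jk}\,b,\,l],\qquad
p_{jk}:=\begin{cases}e_j&\text{if }j=k\ge1,\\ 1&\text{otherwise.}\end{cases}
\]

\begin{proposition}
\label{prop:local}
If $4k<m$, then every $k$-generated subsemigroup of $T_m$ divides the direct product of an aperiodic semigroup and $G$.
\end{proposition}

\begin{proof}
Each generator involves at most four indices, two outer and two inner ones. Hence some $d\in\{1,\dots,m\}$ occurs in no generator. The elements of $T_m$ in which $d$ occurs neither as an outer nor as an inner index form a subsemigroup $T_m(d)$, and it suffices to treat this subsemigroup.

Put $s_i:=g$ for $i<d$ and $s_i:=1$ for $i>d$. Then $q_{ij}=s_i^{-1}s_j$ whenever $i,j\ne d$ and $q_{ij}\ne0$. For the nonzero elements of $R_m^1$ not involving $d$, define
\[
\chi(1):=1,\qquad\chi(i,h,j):=s_ihs_j^{-1}.
\]
We have $\chi(ab)=\chi(a)\chi(b)$ whenever $ab\ne0$, and $\chi(e_j)=1$ for all $j\ne d$.

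Let $t\mapsto\bar t$ be the homomorphism from $T_m$ onto the semigroup $\overline T_m$ obtained by replacing $G$ with the trivial group. The semigroup $\overline T_m$ is aperiodic, since $[i,a,j]^{n+1}=[i,(ap_{ji})^na,j]$ and the middle entries now belong to an aperiodic monoid. Consider the pairs $(\bar t,h)\in\overline T_m\times G$ such that $t=[i,a,j]\in T_m(d)$ and either $a=0$ or $h=\chi(a)$. By the properties of $\chi$, they form a subsemigroup. Each such pair determines $t$, and $(\bar t,h)\mapsto t$ is a homomorphism onto $T_m(d)$.
\end{proof}

In the variables $x_0,\dots,x_m$, define
\[
u:=x_0x_1\cdots x_mx_0,\qquad f_i:=(u\,x_i^2\,u)^\omega,\qquad w_m:=f_1f_2\cdots f_mf_1.
\]

\begin{proposition}
\label{prop:global}
The law $w_m^{\omega+1}=w_m^\omega$ holds in $\bA\vee\CR$ and fails in $T_m$.
\end{proposition}

\begin{proof}
The law holds in $\bA$. In a completely regular semigroup, ($\ast$) shows that the value of each $ux_i^2u$ is $\mathscr H$-related to the value of $u$. So all $f_i$ take the same idempotent value, and $w_m$ takes this value too. Hence the law holds in $\CR$, and therefore in the join.

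In $T_m$, substitute $[i,1,i]$ for $x_i$. Then $u$ takes the value $[0,1,0]$, and both $ux_i^2u$ and $f_i$ take the value $[0,e_i,0]$. Thus $w_m$ takes the value $[0,(1,g,1),0]$, which generates a nontrivial group.
\end{proof}

\section{Main results}
\label{sec:main}

Our first theorem eliminates the search for an aperiodic factor. Its deduction from Corollary~\ref{cor:nu} follows the pattern of Steinberg's treatment of joins via pointlike sets \cite{Ste98}.

\begin{theorem}
\label{thm:uniform}
Given a homomorphism $\psi$ from $X^+$ onto a finite semigroup $S$, one can construct a homomorphism $\nu$ from $X^+$ onto a finite aperiodic semigroup $N$ such that the following hold for every pseudovariety $\bV\subseteq\CR$.
\begin{itemize}
\item[\textup{(a)}] A nonempty set $P\subseteq S$ is $(\bA\vee\bV)$-pointlike if and only if, for some $n\in N$, the set $P\times\{n\}$ is $\bV$-pointlike for $(\psi,\nu)\colon X^+\to S\times N$.
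\item[\textup{(b)}] The semigroup $S$ lies in $\bA\vee\bV$ if and only if it divides $N\times C$ for some $C\in\bV$.
\end{itemize}
\end{theorem}

\begin{proof}
The map $\varphi(w):=(\psi(w),\alf(w))$ is a homomorphism to the product of $S$ and the semilattice of subsets of $X$, and it satisfies \eqref{eq:content}. Let $\nu$ be the homomorphism that Corollary~\ref{cor:nu} provides for this $\varphi$.

(a) Suppose that no set $P\times\{n\}$ is $\bV$-pointlike. For each $n\in N$, choose a homomorphism $\gamma_n$ to a member of $\bV$ that witnesses this, and let $\gamma$ be the direct product of all $\gamma_n$. If $P$ were $(\bA\vee\bV)$-pointlike, there would be words $u_s$, $s\in P$, with $\psi(u_s)=s$ and with a common value under $(\nu,\gamma)$. If $n$ is their common value under $\nu$, this contradicts the choice of $\gamma_n$.

Conversely, suppose that $P\times\{n\}$ is $\bV$-pointlike. It suffices to consider a homomorphism $(\alpha,\gamma)\colon X^+\to N'\times C$ with $N'\in\bA$ and $C\in\bV$. By assumption, there are $c\in C$ and words $u_s$, $s\in P$, such that
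\[
\psi(u_s)=s,\qquad\nu(u_s)=n,\qquad\gamma(u_s)=c.
\]
The pair $\rho:=(\varphi,\gamma)$ is a test and $\nu^{-1}(n)$ is tight, so the set $\{\rho(u_s)\mid s\in P\}$ is $\bA$-pointlike for $\rho$. Hence there are words $v_s$, $s\in P$, with $\rho(v_s)=\rho(u_s)$ and with a common value under $\alpha$. These words satisfy $\psi(v_s)=s$ and have a common value under $(\alpha,\gamma)$. Thus $P$ is $(\bA\vee\bV)$-pointlike.

(b) The `if' part is clear. Let $S\in\bA\vee\bV$. By Lemma~\ref{lem:membership} and (a), for all distinct $s,t\in S$ and all $n\in N$, the pseudovariety $\bV$ separates the languages
\begin{equation}
\label{eq:slices}
\psi^{-1}(s)\cap\nu^{-1}(n)\quad\text{and}\quad\psi^{-1}(t)\cap\nu^{-1}(n).
\end{equation}
Let $\gamma\colon X^+\to C\in\bV$ be the direct product of the finitely many separating homomorphisms. Then $\psi$ factors through $(\nu,\gamma)$, so $S$ divides $N\times C$.
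\end{proof}

\begin{theorem}
\label{thm:transfer}
Let $\bV\subseteq\CR$ be a pseudovariety. If $\bV$ has decidable separation, then $\bA\vee\bV$ is decidable. If the $\bV$-pointlike sets are computable, then so are the $(\bA\vee\bV)$-pointlike sets.
\end{theorem}

\begin{proof}
Given $S$, take $X:=S$ and the natural map $\psi$, and construct $\nu$ as in Theorem~\ref{thm:uniform}. By Lemma~\ref{lem:membership} and Theorem~\ref{thm:uniform}(a), $S\in\bA\vee\bV$ if and only if $\bV$ separates the regular languages \eqref{eq:slices} for all $s\ne t$ and all $n$. This proves the first claim. For the second, compute the $\bV$-pointlike subsets of the finite semigroup $(\psi,\nu)(X^+)$ and apply Theorem~\ref{thm:uniform}(a).
\end{proof}

Combining Theorem~\ref{thm:transfer} with Proposition~\ref{prop:known}, we obtain the answer to the question of Rhodes and Sch\"utzenberger.

\begin{theorem}
\label{thm:AG}
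The pseudovariety $\bA\vee\bG$ is decidable, and its pointlike sets are computable. The pseudovarieties $\bA\vee\bG_p$ for every prime $p$, $\bA\vee\bG_{\mathrm{nil}}$, $\bA\vee\mathbf{Ab}$, and $\bA\vee\CS$ are also decidable.
\end{theorem}

Finally, none of these algorithms can be replaced by checking finitely many laws. For $\bA\vee\bG$, this is Volkov's theorem \cite{Vol95}. Recall that a \emph{band} is a semigroup of idempotents.

\begin{theorem}
\label{thm:nfb}
Let $\bW$ be a pseudovariety with $\bA\subsetneq\bW\subseteq\bA\vee\CR$. Then $\bW$ has no basis of pseudoidentities in finitely many variables. In particular, for $\bV\subseteq\CR$, the join $\bA\vee\bV$ is finitely based if and only if $\bV$ consists of bands.
\end{theorem}

\begin{proof}
As $\bW\ne\bA$, it contains a group $G$ of prime order. Suppose that $\bW$ is defined by pseudoidentities in at most $k$ variables. Then it contains every finite semigroup whose $k$-generated subsemigroups lie in $\bW$. By Proposition~\ref{prop:local}, it contains the semigroup $T_{4k+1}$ built from $G$, which contradicts Proposition~\ref{prop:global}.

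If $\bV$ consists of bands, then $\bA\vee\bV=\bA$ is defined by $x^{\omega+1}=x^\omega$. Otherwise, $\bV$ contains a nontrivial group, and the first claim applies.
\end{proof}

\begin{remark}
A regular language is a Boolean combination of star-free languages and languages recognized by finite groups exactly when its syntactic semigroup lies in $\bA\vee\bG$. Theorem~\ref{thm:AG} thus shows that one can decide whether a regular language has this form, and also whether two regular languages can be separated by a language of this form.
\end{remark}

\begin{remark}
The hypothesis on $\bV$ in the first claim of Theorem~\ref{thm:transfer} cannot be weakened to decidability of $\bV$, in view of the example in \cite{AS03}. We have made no attempt to optimize the algorithm: the alphabets in the proof of Proposition~\ref{prop:partition} grow very fast, and we do not know the computational complexity of membership in $\bA\vee\bG$.
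\end{remark}

\end{document}
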